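\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{kor}[theorem]{Corollary}
\newcommand{\pp}{\refstepcounter{subsection}\par\bigskip\noindent\textit{\thesubsection}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On quantum unique ergodicity for magnetic Laplacians on ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove quantum unique ergodicity at the critical energy for the magnetic Laplacian on every closed complex hyperbolic manifold. The result applies to all eigensections of weight $k\to\infty$ whose eigenvalue exceeds the bottom of the continuous spectrum of the ball by at most $k^{o(1)}$. Neither arithmeticity nor Hecke operators are used, and the classical flow may have a continuum of ergodic measures. We also show that the full critical energy window is quantum uniquely ergodic if and only if the manifold has no proper closed totally geodesic complex submanifold of positive dimension.
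\end{abstract}

\tableofcontents

\section{Introduction}

\pp
Let $L$ be a hermitian line bundle with connection over a closed Riemannian manifold $M$. The Laplacian $\Delta_k=\nabla^*\nabla$ on $L^k$ describes a particle of charge $k$ in the magnetic field given by the curvature of $L$. Consider normalized eigensections with $k\to\infty$ and with eigenvalues $\lambda$ such that $\lambda/k^2\to E>0$. Their distributions in phase space accumulate at probability measures on the sphere bundle of radius $\sqrt E$. We call these measures microlocal lifts; they are also known as semiclassical measures. They are invariant under the magnetic flow.

One speaks of quantum unique ergodicity (QUE) if the Liouville measure is the only microlocal lift. For trivial $L$ and negative curvature this is the conjecture of Rudnick and Sarnak \cite{RS}. Lindenstrauss \cite{Li} proved it for Hecke eigenfunctions on compact arithmetic surfaces.

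\pp
We study closed quotients $M$ of the complex $n$-ball, with the K\"ahler form as magnetic field. There is a critical energy, which we normalize to be $E=1$. The magnetic flow is periodic below it, Anosov above it, and unipotent at $E=1$ (see \cite{DP}, \cite{CFP}).

For $n=1$ the critical flow is the horocycle flow, which is uniquely ergodic \cite{Fu}. This implies QUE at the critical energy, as was observed by Zelditch \cite{Ze}. Charles and Lefeuvre \cite{CL} obtained a polynomial rate, and they also treated the other energies.

For $n\ge2$ this argument breaks down. Call a closed immersed totally geodesic complex submanifold $N$ of $M$ \emph{special} if $0<\dim_\C N<n$. Many ball quotients contain infinitely many of these. The Liouville measure $\mu_N$ of a special submanifold is invariant under the critical flow. Moreover, in the covering of $M$ associated with $N$ there is a compact invariant set at each fixed distance from $N$. Special submanifolds also appear for the ordinary Laplacian, in the support theorem of Athreya, Dyatlov and Miller \cite{ADM}. To our knowledge the QUE problem at the critical energy has not been settled for any $n\ge2$.

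\pp
We normalize the holomorphic sectional curvature to be $-4$ and write the eigenvalues as
\[
\lambda=k^2+n^2+t\ .
\]
On the ball the continuous spectrum is the half-line $t\ge0$. On $M$ every eigenvalue with $t<-1$ is a Landau level $t=-\nu^2$, where $\nu\ge2$ is an integer (Lemma \ref{ladder}). The critical energy corresponds to $t=o(k^2)$.

Our main result (Corollary \ref{que}) is that \emph{on every closed ball quotient, all eigensections with $-1+\epsilon\le t\le k^{o(1)}$ equidistribute in phase space as $k\to\infty$}. Here $\epsilon>0$ is arbitrary.

The result is a special case of Theorem \ref{main}, which covers the whole range $-1+\epsilon\le t=o(k^2)$. In this range \emph{every microlocal lift is a convex combination of the Liouville measures of $M$ and of special submanifolds, and the weight of $\mu_N$ is $O_N(\theta)$ if $t\le k^\theta$}.

\pp
The lower bound on $t$ cannot be dropped. In Theorem \ref{scar} we show that \emph{if $M$ contains a special submanifold, then for each fixed $\nu\ge n$ the Landau levels $t=-\nu^2$ produce singular microlocal lifts}. If $n\le3$, or if $M$ contains a special curve, this holds for every $\nu\ge2$. Thus the behaviour changes within a bounded distance of an eigenvalue of size $k^2$. It also follows (Corollary \ref{iff}) that \emph{QUE holds in the full window $t=o(k^2)$ if and only if there is no special submanifold}.

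For manifolds with special submanifolds we leave two questions open. We do not treat sequences with $t\to-1$, and we do not know whether the weight of $\mu_N$ can be positive when $t$ is a power of $k$.

\pp
The proof has a classical part and a quantum part. In Section \ref{lifts} we construct the lifts by a positive quantization and derive their invariance from the eigenvalue equation. This is the usual scheme; for a fixed vector bundle see Bunke and Olbrich \cite{BO}. In Section \ref{dyn} we use Ratner's theorem \cite{Ra} to locate the ergodic measures. Ratner's theorem was applied to microlocal limits of automorphic forms by Nelson and Venkatesh \cite{NV}.

The main work, in Sections \ref{equi} and \ref{rad}, is to exclude the measures attached to a special submanifold $N$. We separate variables on the covering associated with $N$. The modes which can contribute to these measures have bounded total mass in a tube of radius $R$ around $N$, for $R$ up to a multiple of $\log k$. The reason is that the relevant part of phase space maps to that of $M$ with multiplicity bounded independently of $R$. On the other hand, the radial equation has no bound states above the Landau levels, so each mode spreads its mass over the whole tube. Hence no mass remains near $N$.

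The one exception is a logarithmic concentration at the top of a potential barrier, as in the work of Colin de Verdi\`ere and Parisse \cite{CP}. It is responsible for the condition $\log t=o(\log k)$. For a different magnetic system in which quantum effects exclude invariant measures see Morin and Rivi\`ere \cite{MR}.

\section{Microlocal lifts at the critical energy}\label{lifts}

\pp
Let $V=\C^{n+1}$ carry the hermitian form, linear in the first argument, for which the standard basis is orthogonal with $\ip{e_0}{e_0}=-1$ and $\ip{e_a}{e_a}=1$ for $a\ge1$. Let $G=U(n,1)$ be its isometry group. The quadric
\[
\cA=\{z\in V\mid\ip zz=-1\}
\]
has the Lorentz metric $\Ree\ip{\cdot}{\cdot}$. The ball is $X=\cA/U(1)$, and its tangent space at $[z]$ is the complex orthogonal complement of $z$.

We fix a cocompact lattice $\Gamma\subset G$ in which only scalar matrices have fixed points in $X$, and put $M=\Gamma\backslash X$. Every closed complex hyperbolic manifold arises in this way. The letter $k$ denotes a positive multiple of the order of $\Gamma\cap U(1)$, and $h:=1/k$.

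A section of $L^k$ is a $\Gamma$-invariant function on $\cA$ of weight $k$, that is, $u(e^{is}z)=e^{iks}u(z)$. The connection is differentiation in the directions orthogonal to $z$. If $\Gamma\subset SU(n,1)$, these bundles include, up to complex conjugation, all powers of the canonical bundle. On functions of weight $k$ the operator $\Box=-\operatorname{div}\operatorname{grad}$ of $\cA$ equals $\Delta_k-k^2$. Our eigenvalue equation is therefore
\begin{equation}\label{eig}
\Box\phi=(n^2+t)\phi\ .
\end{equation}

\pp
The next lemma is the classical ladder argument. For the ball compare \cite{PZ}.

\begin{lem}\label{ladder}
Let $k\ge n$, and let $k^2+n^2+t$ be an eigenvalue of $\Delta_k$, possibly twisted by a finite-dimensional unitary representation of $\Gamma$. Then either $t\ge-1$, or $t=-\nu^2$ for an integer $\nu\ge2$ with $\nu\equiv k-n\bmod2$.
\end{lem}
\begin{proof}
We regard an eigensection $\phi$ with eigenvalue $\lambda$ as the function $g\mapsto\phi(ge_0)$. The matrix units $E_{ab}\in\mathfrak{gl}(n+1,\C)$ act by right differentiation. For $a,b\ge1$ we have $E_{ab}\phi=0$ and $E_{a0}^*=-E_{0a}$. Furthermore,
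\[
E_{00}\phi=k\phi\ ,\qquad \lambda\phi=-2\sum_{a\ge1}(E_{0a}E_{a0}+E_{a0}E_{0a})\phi\ .
\]
So the Casimir element $\sum_{a,b\ge0}E_{ab}E_{ba}$ acts by $k^2-\lambda/2$ on the module generated by $\phi$.

The vectors $w=E_{a_10}\cdots E_{a_j0}\phi$, $a_i\ge1$, span a quotient of the $U(n)$-module $\operatorname{Sym}^j\C^n$. On them $E_{00}$, $\sum_{a\ge1}E_{aa}$ and $\sum_{a,b\ge1}E_{ab}E_{ba}$ act by $k-j$, $j$ and $j(j+n-1)$. Using $[E_{a0},E_{0a}]=E_{aa}-E_{00}$ we obtain
\[
4\sum_{a\ge1}E_{a0}^*E_{a0}w=(\lambda-\lambda_j)w\ ,\qquad\lambda_j:=k^2+n^2-(k-n-2j)^2\ .
\]
Hence all products $(\lambda-\lambda_0)\cdots(\lambda-\lambda_j)$ are non-negative. If $\lambda$ is different from $\lambda_0,\dots,\lambda_{j-1}$, it follows that $\lambda\ge\lambda_j$. Now take $j=\lfloor(k-n)/2\rfloor$.
\end{proof}

\pp
We identify $T^*X$ with $TX$. Its points are the pairs $(z,v)$ with $z\in\cA$ and $\ip zv=0$, taken modulo $U(1)$. Put $\zeta:=v-iz$. Then
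\begin{equation}\label{zeta}
\ip z\zeta=-i\ ,\qquad\ip\zeta\zeta=|v|^2-1\ .
\end{equation}

By a \emph{semiclassical operator} we mean a differential operator $P=\sum_{a\le l}C_a\circ(-ih\nabla)^a$ on $L^k$, where the $C_a$ are polynomials in $h$ whose coefficients are tensor fields. Its symbol is the function $p=\sum_aC_a|_{h=0}(v^{\otimes a})$. The symbol of $h^2\Box$ is $\ip\zeta\zeta$. If $Y$ is a $U(1)$-invariant vector field on $\cA$, then $-ihY$ is a semiclassical operator with symbol $\Ree\ip\zeta Y$.

Thus $\zeta$ is the momentum on $\cA$, and the magnetic flow is induced by the geodesic flow of $\cA$. On the unit sphere bundle $SX$ the vector $\zeta$ is null, and null geodesics of $\cA$ are straight lines. So the \emph{critical flow} is
\[
\Phi_s(z,\zeta)=(z+s\zeta,\zeta)\ .
\]

\pp
We use a wave packet transform of the type introduced in \cite{CF}. Fix a radial function $\chi_0\in C_c^\infty(\R^{2n})$ with support in the unit ball and $\|\chi_0\|_2=1$. Let $M'$ be a covering of $M$, and let $u$ be a section of $L^k$ over $M'$. For $y\in T_xM'$ let $u_x(y)\in L^k_x$ be the radial parallel transport of $u(\exp_xy)$. We set
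\[
Wu(x,v):=(2\pi h)^{-n}h^{-n/2}\int_{T_xM'}e^{-i\,v\cdot y/h}\,\chi_0(y/\sqrt h)\,u_x(y)\,dy\ .
\]
Plancherel's theorem and the invariance of the volume of $TM'$ under the geodesic flow show that $W:L^2(M')\to L^2(TM')$ is an isometry. In the same way, for $\Omega\subset M'$ the norm of $Wu$ on $T\Omega$ is at most the norm of $u$ on the $\sqrt h$-neighbourhood of $\Omega$. The transform commutes with pull-back and push-forward along coverings.

All norms are $L^2$-norms, and a subscript indicates the domain. Let $\Omega^+$ be the $2$-neighbourhood of $\Omega$. Let $|P|_\Omega$ be the sum of the $C^1$-norms on $\Omega^+$ of all coefficients of $P$.

\begin{lem}\label{wave}
Let $P$ be a semiclassical operator of order $l$ with symbol $p$. Then
\[
\|WPu-pWu\|_{T\Omega}\le C_l\,h^{1/2}\,|P|_\Omega\sum_{a\le l}\|(h\nabla)^au\|_{\Omega^+}\ .
\]
If $\Delta_ku=\lambda u$ with $|h^2\lambda|\le2$, the sum can be replaced by $\|u\|_{\Omega^+}$. The constant does not depend on $M'$, $\Omega$ or $k$.
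\end{lem}
\begin{proof}
We use normal coordinates and the radial trivialization at $x\in\Omega$. The connection form of $L^k$ is $k$ times a fixed smooth form which vanishes at $y=0$. For $|y|\le\sqrt h$ the operator $P$ therefore differs from $p(x,-ih\partial_y)$ by terms $O(h^{1/2}|P|_\Omega)(h\partial_y)^\gamma$ with $|\gamma|\le l$. The commutator of $p(x,-ih\partial_y)$ with $\chi_0(y/\sqrt h)$ has the same form. The Fourier transform turns $p(x,-ih\partial_y)$ into multiplication by $p(x,v)$.

We apply Plancherel's theorem to the error terms and integrate over $x$. This gives the first assertion, even with the $1$-neighbourhood of $\Omega$ on the right. The second follows from the interior elliptic estimate for $h^2\Delta_k$ on balls of a fixed radius.
\end{proof}

\pp
We call a sequence of normalized solutions $\phi_j$ of (\ref{eig}) on $M$ \emph{critical} if $k_j\to\infty$ and $t_j=o(k_j^2)$.

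\begin{ddd}
A microlocal lift of a critical sequence is a weak limit point of the probability measures $|W\phi_j|^2\,dx\,dv$ on $TM$.
\end{ddd}

\begin{prop}\label{inv}
Every microlocal lift $\mu$ is a $\Phi$-invariant probability measure on $SM$. Along the defining subsequence we have $\ip{P\phi_j}{\phi_j}\to\int p\,d\mu$ for all semiclassical operators $P$.
\end{prop}
\begin{proof}
Lemma \ref{wave} applied to $(h^2\Box)^l$ gives $\|(|v|^2-1)^lW\phi_j\|\to0$ for all $l\ge1$. Hence $\mu$ is a probability measure on $SM$, and the integrals of all symbols converge. Since $W$ is an isometry, Lemma \ref{wave} also gives the second assertion.

The symbol of $ih^{-1}[h^2\Box,P]$ restricts on $SM$ to twice the derivative of $p$ along $\Phi$. The expectation of this operator in $\phi_j$ vanishes. Symbols are dense in $C^1(SM)$, so $\mu$ is invariant.
\end{proof}

By the Stone--Weierstrass theorem the second assertion determines $\mu$. Thus our lifts do not depend on $\chi_0$, and they agree with the semiclassical measures defined by any other quantization.

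\section{Invariant measures of the critical flow}\label{dyn}

\pp\label{cover}
Let $V=V_1\oplus V_2$ be an orthogonal decomposition in which $V_1$ has signature $(m,1)$, $1\le m<n$. We put $d:=n-m$ and write $z=z_1+z_2$, $\zeta=\zeta_1+\zeta_2$. The subspace $V_1$ defines a totally geodesic complex subspace $F\subset X$. The distance $\rho$ from $F$ is given by $\sinh\rho=|z_2|$.

\begin{ddd}
The subspace $F$ is called special if its stabilizer $\Gamma_F\subset\Gamma$ acts cocompactly on it. Its image $N\subset M$ is then a special submanifold, and $\mu_N$ is the image in $SM$ of the normalized Liouville measure of $\Gamma_F\backslash SF$.
\end{ddd}

A special $F$ is determined by the finitely generated group $\Gamma_F$, so there are only countably many. We write $\mu_M$ for the normalized Liouville measure of $SM$.

For special $F$ let $\pi:M_F:=\Gamma_F\backslash X\to M$ be the covering. We use the same letter for its differential, and we put
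\[
\Omega_R:=\{\rho<R\}\subset M_F\ ,\qquad\Sigma_F:=\{\zeta_2=0\}\subset SM_F\ .
\]
The tubes $\Omega_R$ are relatively compact. The set $\Sigma_F$ is a submanifold of positive codimension, defined by the condition $[\zeta]\in\partial F$. On it the function $\rho$ is constant along the flow, and $\Sigma_F\cap\{\rho=0\}=\Gamma_F\backslash SF$.

\pp
Ratner's theorem \cite{Ra} says that a probability measure on $\Gamma\backslash G$ which is invariant and ergodic under a unipotent one-parameter group is the invariant measure on a closed orbit of a closed connected subgroup containing that group.

\begin{prop}\label{ratner}
An ergodic $\Phi$-invariant probability measure on $SM$ is equal to $\mu_M$, or is equal to $\mu_N$ for a special submanifold $N$, or is concentrated on $\pi(\Sigma_F\cap\{\rho>0\})$ for a special subspace $F$.
\end{prop}
\begin{proof}
By (\ref{zeta}) the unipotent elements $U_s:w\mapsto w+is\ip w\zeta\zeta$ of $G$ satisfy $U_s(z,\zeta)=\Phi_s(z,\zeta)$. Since $G$ is transitive on $SX$ with compact stabilizers, $\Phi$ is the quotient of a unipotent flow on $\Gamma\backslash G$ by a compact group. An ergodic measure on $SM$ lifts to an ergodic measure on $\Gamma\backslash G$. By Ratner's theorem it is therefore the image of the invariant measure on $(\Gamma\cap H)\backslash H$ under $g\mapsto\Gamma g(z,\zeta)$, for some $(z,\zeta)\in SX$. Here $H$ is closed and connected, it contains the corresponding elements $U_s$, and $\Gamma\cap H$ is cocompact in $H$.

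The group $H$ has no fixed point in $\partial X$. Indeed, the stabilizer in $\Gamma$ of a boundary point is finite or acts cocompactly on a geodesic. If $H$ had a fixed point, its limit set would therefore consist of two points. Both would be fixed by $U_s$, whose only fixed point is $[\zeta]$.

A closed connected non-compact solvable subgroup of $G$ has exactly one or two fixed points in $\partial X$. It follows that the radical of $H$ is compact. Let $H'$ be the product of the non-compact simple factors of $H$. By the Karpelevich--Mostow theorem \cite{Mo} it has a totally geodesic orbit $F$, on which it induces the connected isometry group. Since $H'$ is normal and has limit set $\partial F$, the group $H$ preserves $F$. So $\Gamma\cap H$ acts cocompactly on $F$.

The $U_s$-orbit of a point $[w]\in F$ is a horocycle in the complex line spanned by $w$ and $\zeta$. Hence $F$ contains this line, and $[\zeta]\in\partial F$. A totally geodesic subspace of $X$ is complex or totally real. Thus $F=X$ or $F$ is special, and in both cases $H$ is transitive on $SF$. If $[z]\in F$, we obtain $\mu_M$ or $\mu_N$. Otherwise the orbit $H(z,\zeta)$ projects into $\Sigma_F\cap\{\rho>0\}$.
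\end{proof}

\pp
We fix a special subspace $F$. A comparison of volumes shows that the fibres of $\pi:\Omega_R\to M$ have $O(e^{2nR})$ elements. Near $\Sigma_F$ there is a much better bound. On $TM_F$ we define
\begin{equation}\label{sigma}
\sigma:=\cosh^2\!\rho\,(|v|^2-1)-|\zeta_2|^2\ ,
\end{equation}
so that $\Sigma_F=\{|v|=1,\ \sigma=0\}$. We consider the sets
\[
\cN_R:=\big\{\rho\le R,\ \big||v|^2-1\big|\le e^{-4R},\ |\sigma|\le e^{-2R}\big\}\subset TM_F\ .
\]

\begin{lem}\label{mult}
The cardinality of the fibres of $\pi:\cN_R\to TM$ is bounded independently of $R\ge0$.
\end{lem}
\begin{proof}
For a point $(z,\zeta)\in TX$ with $\ip\zeta\zeta\le e^{-4R}$ put $w:=e^{-R}z+ie^R\zeta$. By (\ref{zeta}),
\[
\ip ww=-e^{-2R}-2+e^{2R}\ip\zeta\zeta\le-1\ .
\]
So $[w]$ is a point of $X$, and it depends $G$-equivariantly on $(z,\zeta)$. If $(z,\zeta)$ lies over $\cN_R$, then $|z_2|\le e^R/2$ and $|\zeta_2|^2\le2e^{-2R}$. Hence $|w_2|<2$, and $[w]$ lies over $\Omega_2$.

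Thus every coset $\Gamma_F\gamma$ with $\gamma(z,\zeta)\in\cN_R$ satisfies $\gamma[w]\in\Omega_2$. The number of these cosets is bounded by the multiplicity of $\pi:\Omega_2\to M$.
\end{proof}

\section{Equidistribution above the Landau levels}\label{equi}

\pp
The goal of this section is the following theorem.

\begin{theorem}\label{main}
Let $(\phi_j)$ be a critical sequence with $\liminf t_j>-1$ such that $|W\phi_j|^2\to\mu$. Put $\theta:=\liminf\log(2+|t_j|)/\log k_j$. Then
\[
\mu=c_M\,\mu_M+\sum_{N\ \mathrm{special}}c_N\,\mu_N
\]
with $c_M\ge0$ and $0\le c_N\le C_N\theta$. The constant $C_N$ depends only on $M$ and $N$.
\end{theorem}

\begin{kor}\label{que}
Let $M$ be any closed complex hyperbolic manifold. Let $\phi_j$ be normalized eigensections of $\Delta_{k_j}$ with eigenvalues $k_j^2+n^2+t_j$, where $k_j\to\infty$, $\liminf t_j>-1$ and $t_j\le k_j^{o(1)}$. Then $\mu_M$ is the only microlocal lift of $(\phi_j)$. In particular, $|\phi_j|^2dx$ converges weakly to the normalized volume of $M$.
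\end{kor}

We fix a special subspace $F$ and keep the notation of \ref{cover}. Constants may depend on $M$ and $F$. We may assume that $k\ge3n$ and $|h^2\lambda-1|\le1$.

\pp\label{sep}
Let $\cA_1=\cA\cap V_1$, and let $S$ be the unit sphere of $V_2$. In the coordinates $z=x\cosh\rho+y\sinh\rho$, $x\in\cA_1$, $y\in S$, we have
\begin{equation}\label{polar}
\Box=-\frac1J\partial_\rho J\partial_\rho+\frac{\Box_1}{\cosh^2\rho}+\frac{\Delta_S}{\sinh^2\rho}\ ,\qquad J=\cosh^{2m+1}\!\rho\,\sinh^{2d-1}\!\rho\ .
\end{equation}
Here $\Box_1$ and $\Delta_S$ are the operators $-\operatorname{div}\operatorname{grad}$ of $\cA_1$ and $S$.

Consider the square integrable functions of total weight $k$ on the compact manifold $\Gamma_F\backslash(\cA_1\times S)$. We decompose them according to the degree $\ell$ of spherical harmonics in $y$ and to the weight $k_1$ in $x$. Then $|k-k_1|\le\ell$. On each summand $\Box_1+k_1^2$ is a twisted magnetic Laplacian of the closed manifold $\Gamma_F\backslash F$. So there is an orthonormal basis of smooth functions $\omega$ with
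\[
\Delta_S\,\omega=(\alpha^2-(d-1)^2)\,\omega\ ,\qquad\Box_1\omega=(m^2-\beta^2)\,\omega\ .
\]
Here $\alpha=\ell+d-1\in\nat_0$, and $\beta$ is non-negative or purely imaginary. We call these functions \emph{modes}.

We call a pair $(\alpha,\beta)$ of this form \emph{admissible} if $\beta\in\Z$ or $\beta^2\le(\alpha+1)^2$. This is a closed condition, and it holds for every mode. For $k_1\ge m$ it follows from Lemma \ref{ladder} applied to $\Gamma_F\backslash F$. For $k_1<m$ we have $\beta^2\le m^2+k_1^2$ and $\alpha\ge k-k_1\ge m+|k_1|$.

\pp
Let $\phi$ be a normalized solution of (\ref{eig}) on $M$. We expand
\[
\pi^*\phi=J^{-1/2}\sum_\omega f_\omega(\rho)\,\omega\ .
\]
By (\ref{polar}) each coefficient solves the radial equation
\begin{equation}\label{ode}
f''+qf=0\ ,\qquad q=t-\frac{D}{\cosh^2\rho}-\frac{\alpha^2-\frac14}{\sinh^2\!\rho\,\cosh^2\rho}\ ,\qquad D:=\alpha^2-\beta^2\ .
\end{equation}
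Since $J^{-1/2}f_\omega$ is bounded at $0$, the solution $f_\omega$ is \emph{regular}, that is, it is $\rho^{\alpha+1/2}$ times an even analytic function.

For a set $I$ of modes let $\phi_I$ be the partial sum over $\omega\in I$. We normalize the measure on $\cA_1\times S$ such that
\begin{equation}\label{pars}
\|\phi_I\|^2_{\{a<\rho<b\}}=\sum_{\omega\in I}\int_a^b|f_\omega|^2\ .
\end{equation}
Each summand of $\phi_I$ is locally bounded and solves (\ref{eig}) outside a submanifold of codimension at least two. Hence it solves (\ref{eig}) on all of $M_F$. The same is true of $\phi_I$, and
\begin{equation}\label{crude}
\|\phi_I\|_{\Omega_R}\le\|\pi^*\phi\|_{\Omega_R}\le Ce^{nR}\ .
\end{equation}

\pp
The first ingredient of the proof says that regular solutions spread out. We call $(\alpha,\beta,t)$ \emph{exceptional} if
\[
t\ge2\ ,\qquad\alpha^2\le t\ ,\qquad0\le D\le2t\ .
\]

\begin{prop}\label{spread}
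Let $f$ denote a regular solution of (\ref{ode}).
\begin{enumerate}
\item Let $t_0>-1$, $\eta>0$ and $0<a<b$. Then there exists $R\ge b+1$ such that
\[
\int_a^b|f|^2\le\eta\int_0^R|f|^2
\]
for all admissible $(\alpha,\beta)$ and all $t\ge t_0$. For those triples which are not exceptional the same holds with $a$ replaced by $0$.
\item There is an absolute constant $C$ such that for all exceptional triples and all $R\ge1$
\[
\int_0^1|f|^2\le\frac{C\log t}R\int_0^R|f|^2\ .
\]
\end{enumerate}
\end{prop}

We prove this proposition in Section \ref{rad}. In the rest of the present section we deduce Theorem \ref{main} from it.

\pp
The number $D$ is the eigenvalue on $\omega$ of the operator
\[
\mathbf D:=\Box_1+\Delta_S+(d-1)^2-m^2\ .
\]

\begin{lem}\label{symb}
The operator $h^2\mathbf D$ is a semiclassical operator on $M_F$. Its symbol is the function $\sigma$ of (\ref{sigma}), and $|h^2\mathbf D|_{\Omega_R}\le e^{CR}$ for $R\ge1$.
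\end{lem}
\begin{proof}
The operators $\Box_1$ and $\Delta_S$ are given by quadratic central elements of the enveloping algebra of $U(V_1)\times U(V_2)$. So $\mathbf D$ is a quadratic polynomial in vector fields coming from the Lie algebra of $G$. These fields and their covariant derivatives grow at most exponentially with the distance from a base point. Since $\mathbf D$ is invariant under $\Gamma_F$, which is cocompact on $F$, we get the estimate.

The symbols of $h^2\Box_1$ and $h^2\Delta_S$ are
\[
\cosh^2\!\rho\,\ip{\zeta_1}{\zeta_1}+(\Ree\ip{z_1}{\zeta_1})^2\quad\mbox{and}\quad\sinh^2\!\rho\,|\zeta_2|^2-(\Ree\ip{z_2}{\zeta_2})^2\ .
\]
By (\ref{zeta}) we have $\Ree\ip{z_1}{\zeta_1}=-\Ree\ip{z_2}{\zeta_2}$ and $\ip{\zeta_1}{\zeta_1}=|v|^2-1-|\zeta_2|^2$. So the sum is $\sigma$.
\end{proof}

\pp
The second ingredient improves (\ref{crude}) for the modes on which $h^2\mathbf D$ is small.

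\begin{lem}\label{upper}
There is a constant $C_0$ with the following property. If all modes in $I$ satisfy $h^2|D|\le\delta$, then for all $R\ge1$
\[
\|\phi_I\|^2_{\Omega_R}\le C_0+e^{C_0R}\big(\delta+|h^2\lambda-1|+h^{1/2}\big)\ .
\]
\end{lem}
\begin{proof}
We write $\mathcal E$ for any quantity bounded by $e^{CR}(\delta+|h^2\lambda-1|+h^{1/2})$. Let $\chi=\chi(\rho)$ be a cut-off function with values in $[0,1]$ and $|\chi'|\le2$, which equals $1$ on $\Omega_R$ and is supported in $\Omega_{R+1}$. The orthogonality of the modes, Lemma \ref{wave} and (\ref{crude}) give
\begin{equation}\label{pair}
\|\chi\phi_I\|^2=\ip{\chi\phi_I}{\chi\pi^*\phi}=\ip{\chi W\phi_I}{\chi\pi^*W\phi}+\mathcal E
\end{equation}
and $\|\chi W\phi_I\|=\|\chi\phi_I\|+\mathcal E$.

By (\ref{pars}) we have $\|h^2\mathbf D\phi_I\|\le\delta\|\phi_I\|$ on every tube. Moreover $h^2\Box\phi_I=(h^2\lambda-1)\phi_I$. Lemmas \ref{wave} and \ref{symb} therefore show that
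\[
\|\sigma W\phi_I\|_{T\Omega_{R+1}}+\|(|v|^2-1)W\phi_I\|_{T\Omega_{R+1}}=\mathcal E\ .
\]
On $T\Omega_{R+1}\setminus\cN_{R+1}$ one of the functions $|\sigma|$ and $\big||v|^2-1\big|$ is at least $e^{-4R-4}$. Using (\ref{crude}) again, we see that this set contributes $\mathcal E$ to (\ref{pair}).

By Lemma \ref{mult} we have $\|\pi^*W\phi\|_{\cN_{R+1}}\le C\|W\phi\|=C$, where $C$ is independent of $R$. Altogether $\|\chi\phi_I\|^2\le C\|\chi\phi_I\|+\mathcal E$. This implies the assertion.
\end{proof}

\pp
The last ingredient says that these modes account for all the mass on $\Sigma_F$. Let $\phi_j$ and $\mu$ be as in Theorem \ref{main}. Let $\pi^*\mu$ be the Radon measure on $SM_F$ which agrees locally with $\mu$. Let $\phi_{j,\delta}$ be the partial sum of $\pi^*\phi_j$ over all modes with $h_j^2|D|\le\delta$.

\begin{lem}\label{lower}
For every $\delta>0$ and every relatively compact open set $U\subset M_F$ we have
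\[
\pi^*\mu(\Sigma_F\cap TU)\le\liminf_j\|\phi_{j,\delta}\|_U^2\ .
\]
\end{lem}
\begin{proof}
Dividing each of the remaining terms of the expansion by $h_j^2D$, we can write $\pi^*\phi_j-\phi_{j,\delta}=h_j^2\mathbf Du_j$. Here $u_j$ solves (\ref{eig}) and satisfies $\|u_j\|_{\Omega_R}\le C\delta^{-1}e^{nR}$. By Lemma \ref{wave},
\[
W\pi^*\phi_j=W\phi_{j,\delta}+\sigma Wu_j+o(1)\qquad\mbox{in }L^2(TU)\ .
\]
Let $K\subset\Sigma_F\cap TU$ be compact, and let $K'$ be an open neighbourhood of $K$ with compact closure in $TU$. Then
\[
\pi^*\mu(K)^{1/2}\le\liminf_j\|W\pi^*\phi_j\|_{K'}\le\liminf_j\|\phi_{j,\delta}\|_U+C_U\,\delta^{-1}\sup_{K'}|\sigma|\ .
\]
Since $\sigma$ vanishes on $K$, the last term tends to zero as $K'$ shrinks to $K$.
\end{proof}

\pp
We can now prove Theorem \ref{main}. After passing to a subsequence we may assume that $t_j\ge t_0>-1$ and that $\theta$ is a limit.

Let $\eta>0$ and $0<a<1\le b$. Choose $R$ as in Proposition \ref{spread}(1), and put $\delta:=e^{-C_0R}$. By Lemma \ref{upper} we have $\|\phi_{j,\delta}\|^2_{\Omega_R}\le C_0+2$ for large $j$. We sum the inequality of the proposition over the modes and apply Lemma \ref{lower}. This gives $\pi^*\mu(\Sigma_F\cap\{a<\rho<b\})\le(C_0+2)\eta$. Since $\eta$, $a$ and $b$ are arbitrary,
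\begin{equation}\label{off}
\pi^*\mu(\Sigma_F\cap\{\rho>0\})=0\ .
\end{equation}

Next let $\phi_j^{\rm ex}$ be the partial sum over the modes for which $(\alpha,\beta,t_j)$ is exceptional. The same argument with $U=\Omega_1$ gives
\begin{equation}\label{on}
\pi^*\mu(\Sigma_F\cap\{\rho=0\})\le\limsup_j\|\phi_j^{\rm ex}\|^2_{\Omega_1}\ .
\end{equation}
If $t_j<2$, then $\phi_j^{\rm ex}=0$. If $2\le t_j\le k_j$, then the exceptional modes satisfy $h_j^2|D|\le2h_j$, and $h_j^2\lambda_j-1=O(h_j)$. Lemma \ref{upper} then shows that $\phi_j^{\rm ex}$ has bounded norm on the tube of radius $(2C_0)^{-1}\log k_j$. By Proposition \ref{spread}(2),
\[
\|\phi_j^{\rm ex}\|^2_{\Omega_1}\le C\,\frac{\log t_j}{\log k_j}\ .
\]
For $t_j>k_j$ this inequality follows from (\ref{crude}). So the right-hand side of (\ref{on}) is at most $C\theta$.

For every Borel set $B\subset SM_F$ we have $\mu(\pi(B))\le\pi^*\mu(B)$. Equation (\ref{off}) holds for each of the countably many special subspaces. By Propositions \ref{inv} and \ref{ratner}, almost every ergodic component of $\mu$ is therefore $\mu_M$ or some $\mu_N$. The bound for $c_N$ follows from (\ref{on}). \qed

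\section{The radial equation}\label{rad}

\pp
In this section we prove Proposition \ref{spread}. The regular solutions of (\ref{ode}) form a one-dimensional space, so we may assume that $f$ is real.

Put $t=r^2$. The solution with leading term $\rho^{\alpha+1/2}$ is a Jacobi function in Liouville normal form (see \cite{Ko}, Section 2):
\[
f_0=\sinh^{\alpha+\frac12}\!\rho\,\cosh^{\beta+\frac12}\!\rho\ {}_2F_1\Big(\tfrac{\alpha+\beta+1+ir}2,\tfrac{\alpha+\beta+1-ir}2;\alpha+1;-\sinh^2\rho\Big)\ .
\]
By the connection formula for ${}_2F_1$, its behaviour at infinity is governed by
\begin{equation}\label{cf}
c(r)=\frac{2^{-ir}\,\Gamma(\alpha+1)\,\Gamma(ir)}{\Gamma\big(\frac{\alpha+1+\beta+ir}2\big)\,\Gamma\big(\frac{\alpha+1-\beta+ir}2\big)}\ .
\end{equation}
For $r>0$ we have $f_0=2\Ree(c(r)e^{ir\rho})+o(1)$, and this relation may be differentiated in $\rho$ and $r$. For $ir=\nu>0$ we have $e^{-\nu\rho}f_0\to c(-i\nu)$.

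\begin{lem}\label{nobound}
If $(\alpha,\beta)$ is admissible and $t>-1$, then $f_0\notin L^2(0,\infty)$.
\end{lem}
\begin{proof}
Let $t\ge0$. Since $q-t$ decays exponentially, $f_0$ is asymptotic to a non-zero solution of $f''+tf=0$. Now let $t=-\nu^2$ with $0<\nu<1$. Then $c(-i\nu)$ vanishes only if $\beta\in\alpha+1+\nu+2\nat_0$. This is excluded by admissibility.
\end{proof}

\pp
Suppose that part (1) is false. Then there are $R_j\to\infty$ and regular solutions $f_j$, with parameters $(\alpha_j,\beta_j,t_j)$, such that $\int_0^{R_j}f_j^2=1$ and one of the following holds for all $j$:
\begin{itemize}
\item[(i)] $\int_a^bf_j^2>\eta$;
\item[(ii)] $\int_0^bf_j^2>\eta$, and the parameters are not exceptional.
\end{itemize}
We pass to subsequences without further notice. Put $\Lambda_j:=\alpha_j^2+|D_j|+|t_j|$.

Assume first that $\Lambda_j$ is bounded. Then $\alpha_j$ is constant and the other parameters converge. The corresponding functions $f_0$ converge locally uniformly on $[0,\infty)$. The factors $f_j/f_0$ are bounded away from zero by (i) or (ii). Hence the limiting function $f_0$ is square integrable, which contradicts Lemma \ref{nobound}.

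So we have $\Lambda_j\to\infty$ and $\Lambda_j^{-1}(\alpha_j^2,D_j,t_j)\to(A_*,D_*,t_*)$. Here $A_*,t_*\ge0$ and $A_*+|D_*|+t_*=1$. The functions $q_j/\Lambda_j$ converge in $C^\infty(0,\infty)$ to the function $q_*$ given by
\[
q_*\cosh^2\rho=t_*\cosh^2\rho-D_*-\frac{A_*}{\sinh^2\rho}\ .
\]
The right-hand side has positive derivative or is a non-zero constant. Hence $q_*$ has at most one zero in $(0,\infty)$, and this zero is simple. The set $\{q_*>0\}$ is empty or a half-line.

\pp
The function $y=f^2$ satisfies
\begin{equation}\label{square}
y''+2qy=2f'^2\ge0\ ,\qquad y'''+4qy'+2q'y=0\ .
\end{equation}
Let $\mm$ be a vague limit on $[0,\infty)$ of the measures $y_j\,d\rho$. Its mass is at most $1$. We divide (\ref{square}) by $\Lambda_j$ and obtain
\[
q_*\mm\ge0\ ,\qquad2q_*\mm'+q_*'\mm=0
\]
in the sense of distributions on $(0,\infty)$.

The inequality shows that $\mm$ vanishes where $q_*<0$. Where $q_*>0$, the equation shows that $\mm$ is a multiple of $q_*^{-1/2}d\rho$. This multiple is zero, because $q_*$ is bounded at infinity and $\mm$ is finite. An atom at a simple zero $\rho_0$ is impossible as well, since $2q_*\delta_{\rho_0}'+q_*'\delta_{\rho_0}=-q_*'(\rho_0)\delta_{\rho_0}$.

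Thus $\mm$ is concentrated at $\rho=0$. This excludes (i). In case (ii) it shows that $\mm(\{0\})\ge\eta$.

\pp
We now examine the atom at $0$. If $A_*>0$, then $q_j<0$ on a fixed interval $(0,\rho_1)$ for all large $j$. By (\ref{square}) the function $y_j\ge0$ is convex there. It vanishes at $0$, so it is increasing. This is incompatible with concentration at $0$. Hence $A_*=0$.

Put $g:=\sinh\rho\cosh\rho$. Since $g^2q=tg^2-D\sinh^2\rho-(\alpha^2-\frac14)$, we have
\[
g'''+4qg'+2q'g=g'''+\frac2g(g^2q)'=4\big((t+1)\cosh2\rho-D\big)\ .
\]
Let $\chi\in C_c^\infty[0,\infty)$ equal $1$ near $0$. We multiply the second equation of (\ref{square}) by $g\chi$ and integrate by parts. The boundary term at $0$ is the limit of $gy''-g'y'+g''y+4qgy$. For $y=\rho^{2\alpha+1}(1+O(\rho^2))$ this expression equals
\[
\rho^{2\alpha}\big((2\alpha+1)2\alpha-(2\alpha+1)-(4\alpha^2-1)\big)+O(\rho^{2\alpha+2})=O(\rho^{2\alpha+2})\ .
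\]
So the boundary term vanishes, and we get
\[
\int\chi\,\big((t_j+1)\cosh2\rho-D_j\big)\,y_j=O\Big(\Lambda_j\int_{\supp\chi'}y_j\Big)=o(\Lambda_j)\ .
\]
In the limit, $(t_*-D_*)\,\mm(\{0\})=0$. Therefore $(A_*,D_*,t_*)=(0,\frac12,\frac12)$, and the parameters are exceptional for large $j$. This contradicts (ii) and proves part (1).

\pp
We turn to part (2). Let the triple be exceptional and $r=\sqrt t$. We normalize $f$ by $f=\cos(r\rho+\vartheta)+o(1)$, where $\vartheta(r)=\arg c(r)$. A dot denotes the derivative in $r$ for fixed $\alpha$ and $\beta$.

Since $\beta^2\le\alpha^2$, the two arguments in the denominator of (\ref{cf}) have real part at least $\frac12$. Their modulus is $O(r)$. For $\Ree w\ge0$ and $|w|\ge\frac12$ we have $|\Gamma'(w)/\Gamma(w)|\le C\log(2+|w|)$. Hence
\[
|\dot\vartheta|\le C\log t\ .
\]
We have $(f'\dot f-f\dot f')'=2rf^2$, and $f'\dot f-f\dot f'$ tends to $0$ as $\rho\to0$. Integration gives the Maass--Selberg relation
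\begin{equation}\label{ms}
\int_0^Tf^2=\frac{T+\dot\vartheta}2+\frac{\sin(2rT+2\vartheta)}{4r}+o(1)\ ,\qquad T\to\infty\ .
\end{equation}

For $\rho\ge1$ we have $|q-t|\le Cte^{-2\rho}$. Put $T_0:=1+\log t$. The Volterra equation
\[
f(\rho)=\cos(r\rho+\vartheta)+\frac1r\int_\rho^\infty\sin\big(r(s-\rho)\big)\,(t-q(s))\,f(s)\,ds
\]
and Gronwall's lemma give $|f(\rho)-\cos(r\rho+\vartheta)|\le Cre^{-2\rho}$ for $\rho\ge T_0$. Consequently
\begin{equation}\label{far}
\int_{T_0}^Tf^2=\frac{T-T_0}2+O(1)\qquad\mbox{for all }T\ge T_0\ ,
\end{equation}
with an absolute constant.

We subtract (\ref{far}) from (\ref{ms}) and let $T\to\infty$. This gives $\int_0^{T_0}f^2\le C\log t$. By (\ref{far}) we also have $\int_0^Rf^2\ge R/4$ as soon as $R\ge C\log t$. This proves part (2) for such $R$. For smaller $R$ it is trivial. The proof of Proposition \ref{spread} is complete. \qed

\section{Concentration in the Landau levels}\label{land}

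\pp
At the Landau levels the radial equation does have bound states. In this section we show that they give rise to eigensections on $M$. The same construction shows that, when special submanifolds exist, the range of Corollary \ref{que} contains eigenvalues for all large $k$.

\begin{theorem}\label{scar}
Assume that $M$ has special submanifolds, and let $m$ be their minimal complex dimension.
\begin{enumerate}
\item Let $\nu\ge2$ be an integer with $\nu>2m-n$. For all large $k\equiv n+\nu\bmod2$ there are normalized eigensections $\phi_k$ with eigenvalue $k^2+n^2-\nu^2$ such that every microlocal lift of $(\phi_k)$ is singular with respect to $\mu_M$.
\item For every $t>0$ the distance from $k^2+n^2+t$ to the spectrum of $\Delta_k$ tends to zero as $k\to\infty$.
\end{enumerate}
\end{theorem}

For at least one of the values $\nu=n$ and $\nu=n+1$, infinitely many of our weights $k$ have the required parity. Combining the theorem with Propositions \ref{inv} and \ref{ratner}, we obtain the following criterion.

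\begin{kor}\label{iff}
Every critical sequence on $M$ has $\mu_M$ as its only microlocal lift if and only if $M$ has no special submanifold.
\end{kor}

\pp
We fix a special subspace $F$ of the minimal dimension $m$.

\begin{lem}\label{inj}
The map $\pi:\Sigma_F\to SM$ is injective.
\end{lem}
\begin{proof}
Otherwise $\partial F$ meets $\partial F'$ for a $\Gamma$-translate $F'\ne F$. The groups $\Gamma_F$ and $\Gamma_{F'}$ are quasiconvex in the hyperbolic group $\Gamma$. The intersection of two quasiconvex subgroups is quasiconvex, and its limit set is the intersection of their limit sets \cite{GMRS}. So $\Gamma_F\cap\Gamma_{F'}$ is infinite, and $\partial F\cap\partial F'$ has at least two points. It follows that $F\cap F'$ is a complex subspace of positive dimension with boundary $\partial F\cap\partial F'$. By quasiconvexity $\Gamma_F\cap\Gamma_{F'}$ acts cocompactly on it. This contradicts the minimality of $m$.
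\end{proof}

\pp
We need modes whose parameters do not depend on $k$. We use Langlands' theorem \cite{La} in the following form. Let $\Lambda\subset U(m,1)$ be a cocompact lattice whose elliptic elements are scalar. Then every integrable discrete series representation which is trivial on these scalars occurs in $L^2(\Lambda\backslash U(m,1))$. Indeed, in the trace formula for a matrix coefficient the non-elliptic orbital integrals vanish, and the central terms are positive. The compact centre of $U(m,1)$ does not affect this argument.

\begin{lem}\label{modes}
Let $\beta>m$ be an integer, and let $k\in m+\beta+2\nat_0$. Then there is a mode $\omega_k$ of weight $k$ with $\ell=0$ and parameter $\beta$.
\end{lem}
\begin{proof}
Consider the sections of $L^k$ over $F$ which are radial about a point. Formula (\ref{polar}) applies to them, with $(n,m)$ replaced by $(m,0)$. The eigenvalue equation $\Box_1u=(m^2-\beta^2)u$ becomes (\ref{ode}) with the parameters $(m-1,k,-\beta^2)$. The function (\ref{cf}) vanishes at this point. So there is a radial eigensection which decays like $e^{-(m+\beta)\rho}$.

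The volume of $F$ grows like $e^{2m\rho}$. Hence this section is a matrix coefficient of an integrable discrete series representation of $U(V_1)$ which has a $U(m)$-fixed vector of weight $k$. By Langlands' theorem the representation occurs in $L^2(\Gamma_F\backslash U(V_1))$. The image of that vector is the required function on $\Gamma_F\backslash\cA_1$.
\end{proof}

\pp
Fix $\beta$ and $\omega_k$ as in Lemma \ref{modes}. Let $\pi_*$ denote summation over the fibres of $\pi$.

\begin{lem}\label{push}
Let $w$ be a smooth even function supported in $(-R,R)$, and put $u_k:=w(\rho)\omega_k$. Then $\|\pi_*u_k\|=\|u_k\|+o(1)$ as $k\to\infty$. The mass of $|W\pi_*u_k|^2$ outside any neighbourhood of the compact set $\pi(\Sigma_F\cap\{\rho\le R\})$ tends to zero.
\end{lem}
\begin{proof}
By (\ref{polar}) the norms of $u_k$, $\Box u_k$ and $\mathbf Du_k$ do not depend on $k$. Since $h^2\Delta_k=1+h^2\Box$, the norms $\|(h\nabla)^au_k\|$, $a\le2$, are bounded. By Lemma \ref{wave} both $(|v|^2-1)Wu_k$ and $\sigma Wu_k$ tend to zero in $L^2$. So $Wu_k$ concentrates on $K:=\Sigma_F\cap\{\rho\le R\}$.

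By Lemma \ref{inj} the local diffeomorphism $\pi$ is injective on the compact set $K$, and hence on a neighbourhood of $K$ in $TM_F$. On functions supported in this neighbourhood $\pi_*$ is an isometry. On functions supported in $T\Omega_{R+1}$ it is bounded. Since $W\pi_*=\pi_*W$, both assertions follow.
\end{proof}

\pp
We now prove Theorem \ref{scar}. Let $f$ be a non-zero regular solution of (\ref{ode}) with parameters $(d-1,\beta,t)$. Let $\chi\in C_c^\infty(-1,1)$ be even and equal to $1$ on $[-\frac12,\frac12]$. For $R\in\nat$ we put
\[
u_{k,R}:=\chi(\rho/R)\,J^{-1/2}f\,\omega_k\ .
\]
Then
\begin{equation}\label{err}
(\Box-n^2-t)u_{k,R}=-J^{-1/2}\big(2R^{-1}\chi'(\rho/R)f'+R^{-2}\chi''(\rho/R)f\big)\,\omega_k\ .
\end{equation}
Lemma \ref{push} applies to both sections, and $\pi_*$ commutes with $\Box$.

For part (2) we take $\beta\in\{m+1,m+2\}$ according to the parity of $k$. Since $t>0$, the norm of $u_{k,R}$ is of order $R^{1/2}$, while that of (\ref{err}) is $O(R^{-1/2})$. By Lemma \ref{push} and the spectral theorem, the upper limit of the distance in question is $O(1/R)$. Since $R$ is arbitrary, part (2) follows.

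For part (1) we take $t=-\nu^2$ and $\beta=\nu+d$. Then $\beta>m$, and $k$ has the parity required in Lemma \ref{modes}. The regular solution is a multiple of $J^{1/2}\cosh^{-n-\nu}\!\rho$, which decays like $e^{-\nu\rho}$. We normalize it by $\int f^2=1$. As $R\to\infty$, the norm of $u_{k,R}$ tends to $1$ and that of (\ref{err}) tends to $0$.

Let $R_k\to\infty$ sufficiently slowly, and put $\psi_k:=\pi_*u_{k,R_k}$. By Lemma \ref{push} and a diagonal argument,
\[
\|\psi_k\|\to1\ ,\qquad\|(\Box-n^2+\nu^2)\psi_k\|\to0\ ,\qquad\lim_{R\to\infty}\limsup_k\|\psi_k-\pi_*u_{k,R}\|=0\ .
\]
By Lemma \ref{ladder} every eigenvalue of $\Delta_k$ other than $k^2+n^2-\nu^2$ has distance at least $3$ from this number. So this number is an eigenvalue for large $k$. The normalized projection $\phi_k$ of $\psi_k$ to its eigenspace satisfies $\|\phi_k-\psi_k\|\to0$. The second assertion of Lemma \ref{push} now shows that every microlocal lift of $(\phi_k)$ gives full measure to $\pi(\Sigma_F)$. This set has Liouville measure zero. \qed

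\end{document}
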